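\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\allowdisplaybreaks
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\str}{\mathrm{str}}
\newcommand{\uni}{\mathrm{uni}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}
\title{Independence of automatic and multiplicative sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}
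\begin{abstract}
We prove that automatic sequences, in any bases and along any polynomials,
are independent of all finite patterns of values of multiplicative
functions, apart from effects of congruences and size. The averages are
ordinary ones.
\end{abstract}
\maketitle

\section{Introduction}
The value of an automatic sequence at $n$ is computed from the digits of
$n$, and that of a multiplicative function from its prime factors. One
expects the two to share nothing except information about the residue
classes and the size of $n$. Konieczny, Lema\'nczyk and M\"ullner
\cite{KLM} confirmed an exact form of this expectation by determining all
sequences which belong to both classes. On the statistical side, M\"ullner
\cite{Mul} proved that automatic sequences are orthogonal to the M\"obius
function. Lema\'nczyk and M\"ullner \cite{LM} proved that primitive ones
are orthogonal to every bounded aperiodic\footnote{A bounded sequence is
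\emph{aperiodic} if it has mean zero along every infinite arithmetic
progression.} multiplicative function.

These results involve one value of one multiplicative function.
Independence is a statement about all products
$f_1(n+h_1)\cdots f_k(n+h_k)$, the objects of the conjectures of Chowla
and Elliott. Following Tao \cite{Tao}, most theorems on such products use
logarithmic averages or omit some scales \cite{TT}. Ordinary averages are
treated for $k=2$ in the recent preprint \cite{OAI}. The result closest to
ours is due to Frantzikinakis and Host \cite[Theorem~1.3]{FH}: in
logarithmic average, these products are orthogonal to totally ergodic
sequences with mean zero and entropy zero. The Thue--Morse sequence
$\mathbf t(n)\in\{\pm1\}$ is not totally ergodic, and $\mathbf t(n^2)$
has maximal entropy \cite{DMR}.

We prove independence for every $k$, with ordinary averages, for a class
which contains both examples. Call $F\colon\N\to\C$ \emph{polynomially
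automatic} if
\[
 F(n)=\Phi\big(a_1(P_1(n)),\dots,a_r(P_r(n))\big),
\]
where $\Phi$ is any map, the $a_i$ are automatic in arbitrary bases, and
$P_i\in\Z[x]$ satisfy $P_i(\N)\subset\N_0$. Call a bounded sequence
\emph{$N$-structured} if it is a limit of linear combinations of the
sequences $e(bn/N^\ell)n^{it}$ ($b,\ell\in\N_0$, $t\in\R$) in the seminorm
$\|F\|_B=\limsup_X\frac1X\sum_{n\le X}|F(n)|$.

\begin{theorem}\label{main}
Let $F$ be polynomially automatic. If $F$ is aperiodic, then for all
$k\ge1$ and $h_1,\dots,h_k\in\N_0$,
\begin{equation}\label{orth}
 \lim_{X\to\infty}\ \sup_{f_1,\dots,f_k}
 \Big|\frac1X\sum_{n\le X}F(n)f_1(n+h_1)\cdots f_k(n+h_k)\Big|=0,
\end{equation}
where the supremum is over all multiplicative functions with $|f_j|\le1$.
In general $F=F_\str+F_\uni$, where $F_\str$ is $N$-structured for some
$N$, and $F_\uni$ is aperiodic and satisfies \eqref{orth}.
\end{theorem}

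\begin{remark}
Shifts of Dirichlet characters span the periodic sequences, so
aperiodicity is also necessary for \eqref{orth}. No non-pretentiousness is
required of the $f_j$, and they may depend on $X$. As far as we know,
\eqref{orth} is new for every $k\ge2$ even when $F=\mathbf t$.
\end{remark}

Here is a concrete case, in which $\boldsymbol\lambda$ is the Liouville
function. It requires no knowledge of the frequencies of the sign patterns
of $\boldsymbol\lambda$.

\begin{corollary}\label{signs}
Let $P\in\Z[x]$ have degree at least $2$, with $P(\N)\subset\N_0$. Let
$\sigma_j,\sigma'_j\in\{\pm1\}$ for $1\le j\le k$, and let $E$ be the set
of $n\le X$ with $\boldsymbol\lambda(n+j)=\sigma_j$ for all $j$. Then
\[
 \#\{n\in E:\ \mathbf t(P(n+j))=\sigma'_j\text{ for all }j\}
 =2^{-k}\#E+o(X).
\]
\end{corollary}

For $k=1$ the usual tool is the criterion of Daboussi, K\'atai \cite{Kat}
and Bourgain--Sarnak--Ziegler \cite{BSZ}. We prove a criterion which works
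for all $k$.

\begin{theorem}\label{crit}
Let $F\colon\N\to\C$ be bounded. Suppose that for every $\eps>0$ there is
a set $\mathcal M\subset\N$ of positive upper density such that
\begin{enumerate}
\item $\sum_{p\mid m}1/p\le\eps$ for all $m\in\mathcal M$;
\item $x\mapsto\prod_{j=1}^sF_j(\lceil x/m_j\rceil)$ is aperiodic whenever
$s\ge1$, the $m_j\in\mathcal M$ are distinct and $F_j\in\{F,\overline F\}$.
\end{enumerate}
Then $F$ satisfies \eqref{orth}.
\end{theorem}

As in \cite{Tao}, the proof multiplies all arguments by a common integer
and plays entropy against a large deviation bound. Composite multipliers
have been used before, see \cite{Pil,OAI}. Here the entropy bound comes
from Erd\H os's theorem that few integers have a divisor in a given dyadic
interval, and so it is available at a single scale.

Checking the criterion takes two steps. The first shows that arbitrarily
many dilates of an automatic sequence are jointly uncorrelated. The second
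separates different polynomials and bases. It contains Gelfond's problem
\cite{Gel} on digit sums of polynomial values, solved for squares by
Mauduit and Rivat \cite{MR} and for $\mathbf t(n^3)$ by Spiegelhofer
\cite{Sp2}. M\"ullner and Shubin \cite{MS} treat several coprime bases
along the primes, and they report a recent preprint claiming a full
solution of Gelfond's problem. We have not seen that preprint and claim no
priority for the problem. We prove the joint statement which we need. For
this we linearise the polynomials, using sets of the kind found by Haight
\cite{Hai} and Ruzsa \cite{Ruz} and a theorem of Maynard \cite{May}. We then
remove blocks of digits by the method of Spiegelhofer \cite{Sp1}, which is
applied to several bases in \cite{MS}.

Section~\ref{s:aut} collects facts on automatic sequences.
Section~\ref{s:com} reduces Theorem~\ref{main} to certain products.
Section~\ref{s:aux} contains the proof of Theorem~\ref{crit} and some
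lemmata. The two steps above occupy Sections~\ref{s:eq} and~\ref{s:ineq}.
Consequences are drawn in Section~\ref{s:rem}.

\subsection*{Notation}
We write $[N]=\N\cap[1,N]$, $e(x)=e^{2\pi ix}$, $\{x\}$ for the fractional
part and $\|x\|$ for the distance to $\Z$. The symbol $\E$ denotes an
average or an expectation. The letter $p$ is reserved for primes, $\nu_p$
is the $p$-adic valuation, and $\ord_D(q)$ is the order of $q$ modulo $D$.
In a given base, $[w]$ is the value of a word $w$, $|w|$ is its length, and
$(n)_\ell$ is the word of length $\ell$ and value $n$.

\section{Automatic sequences}\label{s:aut}
A sequence $a\colon\N_0\to\C$ is $q$-automatic ($q\ge2$) if its kernel, the
set of sequences $a(q^jn+b)$ with $0\le b<q^j$, is finite. This class does
not change when $q$ is replaced by a power. It is closed under pointwise
operations and under $a(n)\mapsto a(un+v)$, see \cite{AS}.

\begin{lemma}\label{semi}
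Let $\mathcal F$ be a finite family of $q$-automatic sequences. After
replacing $q$ by a power, there is a morphism $\mu$ from the non-empty
words to a finite semigroup $\sM$ with the following properties. For
$b\in\mathcal F$, the value $b([w])$ depends only on $\mu(w)$. Each element
of $\sM$ is the image of a word of each length.
\end{lemma}
\begin{proof}
Let $\mu(w)$ be the map $b(n)\mapsto b(q^{|w|}n+[w])$ on the union of the
kernels. The set of images of single digits has an idempotent power, say
the $j$-th, under multiplication of sets. Call this power $\sM$ and replace
$q$ by $q^j$.
\end{proof}

We regard each $b\in\mathcal F$ also as a function on $\sM$. Two standard
facts on finite semigroups will be used. If $\se$ is an idempotent of the
minimal ideal $\mathsf I$ of $\sM$, then $\se\sM\se$ is a group and
$\mathsf I=\sM\se\sM$. By Ramsey's theorem, every sufficiently long word
has a non-empty factor with idempotent image.

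\subsection{Gowers norms}
A forward (backward) synchronising sequence is an automatic sequence for
which there is a word $w$ with the following property: whenever $w$ occurs
among the last (first) $\ell$ digits of $n$, these digits determine the
value at $n$.

\begin{theorem}[{\cite[Theorems A and C]{BKM}}]\label{bkm}
If $a$ is automatic and aperiodic, then for each $k$ there is $c>0$ with
$\|a\|_{U^k[0,N)}\ll N^{-c}$. Every $q$-automatic sequence is the sum of an
aperiodic $q$-automatic sequence and a function of three sequences: a
periodic one, and a forward and a backward synchronising one in a base
which is a power of $q$.
\end{theorem}

\begin{lemma}\label{box}
Let $a$ be $q$-automatic and aperiodic, let $c_1,c_2$ be digits and
$k\ge2$. Let $g$ be the $K$-periodic function with
$g(z)=a(q(c_1K+z)+c_2)$ for $0\le z<K$. If $z_0\in\Z$, $|F_j|\le1$ and
$F_j$ does not depend on $z_j$, then
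\[
 \E_{0\le z_1,\dots,z_k<K}\ g(z_0+z_1+\dots+z_k)\prod_{j=1}^kF_j(z_1,\dots,z_k)
 \ll K^{-c},
\]
where $c>0$ and the implied constant depend only on $a,q,k$.
\end{lemma}
\begin{proof}
Assume $0\le z_0<K$. The factor involving $g$ is a signed sum of $O(1)$
terms $(a1_{[0,N)})(N_0+qz_1+\dots+qz_k)$ with $N\asymp K$ and $N_0\ll K$.
Regard the $qz_j$ as variables in a sufficiently large cyclic group of
order $O(K)$, and absorb the restriction on each of them into one of the
$F_i$ with $i\ne j$. Then $k$ applications of the Cauchy--Schwarz
inequality bound each term by $O(\|a\|_{U^k[0,N)})$.
\end{proof}

\section{Comments on the main theorem}\label{s:com}
Polynomials inside automatic sequences will from now on be non-constant,
have integer coefficients and map $\N$ to $\N_0$. Call two pairs $(q,P)$
and $(\tilde q,\tilde P)$ \emph{equivalent} if $q,\tilde q$ are
multiplicatively dependent and $P',\tilde P'$ are proportional. Factors
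belonging to equivalent pairs may correlate, as $\mathbf t(n^2)$ and
$\mathbf t(2n^2+1)$ do. They can, however, be merged into one.

\begin{lemma}\label{merge}
If $P_1,\dots,P_r$ have proportional derivatives, then $P_i=u_iP+v_i$ for a
polynomial $P$ as above, with $u_i\in\N$, $v_i\in\N_0$ and
$\gcd(u_1,\dots,u_r)=1$.
\end{lemma}
\begin{proof}
Put $v_i=\min_\N P_i$. The $P_i-v_i$ are positive rational multiples of one
another. Let $P$ be the generator, with positive leading coefficient, of
the cyclic group which they span.
\end{proof}

\begin{definition}
A \emph{uniform product} is a sequence $\prod_{i=0}^ra_i(P_i(n))$, $r\ge0$,
where $a_i$ is $q_i$-automatic, $a_0$ is aperiodic, and no $(q_i,P_i)$ with
$i\ge1$ is equivalent to $(q_0,P_0)$.
\end{definition}

\begin{lemma}\label{decomp}
Every polynomially automatic sequence is the sum of an $N$-structured
sequence, for some $N$, and finitely many uniform products.
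\end{lemma}
\begin{proof}
Splitting according to the values of the $a_i$ and applying
Lemma~\ref{merge}, we reduce to a product $\prod a_i(P_i(n))$ with pairwise
inequivalent $(q_i,P_i)$. Decompose each $a_i$ by Theorem~\ref{bkm} and
expand. All terms but one are uniform products. The $N$-structured
sequences form an algebra, which grows when $N$ is replaced by a multiple.
It therefore suffices to treat $b(P(n))$ with $b$ synchronising in base $q$.

In the forward case, $b(P(n))$ agrees for large $n$ with a
$q^\ell$-periodic sequence, unless the last $\ell$ digits of $P(n)$ avoid
$w$. The $q$-adic integers avoiding $w$ form a null set. So does its
preimage under $P$, since on each $\Z_p$ the map $P$ is locally a
similarity away from the zeros of $P'$. Hence the density of exceptions
tends to $0$ as $\ell\to\infty$.

In the backward case, $b(P(n))$ agrees for large $n$ with a step function
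of $\{\log_qP(n)\}$, unless this number lies in a finite union of intervals
of arbitrarily small total length. Now
$\log P(n)=\deg P\cdot\log n+\text{const}+o(1)$. So the $n$ with
$\{\log_qP(n)\}$ in an interval $I$ have upper density $O(|I|)$, and it
remains to approximate the step function by trigonometric polynomials.
\end{proof}

Theorem~\ref{main} is thus reduced to the following statement.

\begin{proposition}\label{unif}
Uniform products are aperiodic and satisfy \eqref{orth}.
\end{proposition}

Indeed, this gives the decomposition $F=F_\str+F_\uni$. By partial
summation, aperiodic sequences are orthogonal to structured ones. If $F$ is
aperiodic, then so is $F_\str$, which is therefore orthogonal to itself.
Hence $\|F_\str\|_B=0$ and $F$ satisfies \eqref{orth}.

\section{Auxiliary lemmata}\label{s:aux}
\subsection{The criterion}
Let $\delta(A)$ be the density of the integers having a divisor in
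$(A,2A]$. Erd\H os \cite{Erd} proved that $\delta(A)\to0$ as $A\to\infty$.

\begin{proof}[Proof of Theorem~\ref{crit}]
Assume $|F|\le1$. Each point of the unit disc is the mean of two points of
the circle. Choosing between them independently for each $j$ and each prime
power, we may assume $|f_j|=1$.

Fix $0<\eps<1$. There are $c>0$ and arbitrarily large $A\in\N$ for which
$\mathcal S=\mathcal M\cap(A,(1+\eps)A]$ has at least $cA$ elements. Fix
one, and put $L=\prod_{m\in\mathcal S}m$. Below, $o(1)$ refers to
$X\to\infty$ and is uniform in the $f_j$.

Let $x$ be uniform in $[AX]$ and put $n_m=\lceil x/m\rceil$ for
$m\in\mathcal S$. The law of $n_m$ is within $\eps+o(1)$ of the uniform law
on $[X]$ in total variation. By (1), $n_m+h_j$ is coprime to $m$ with
probability at least $1-\eps-o(1)$. Let $\tilde f_j$ be $f_j$ rounded to a
nearest $J$-th root of unity, where $J=\lceil1/\eps\rceil$. For a suitable
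$\zeta$ with $|\zeta|=1$, the modulus of the average in \eqref{orth} is
\begin{equation}\label{lift}
 \E_x\E_{m\in\mathcal S}\re\big(g_m(x)F(n_m)\big)+O(k\eps)+o(1),
\end{equation}
where
\[
 g_m(x)=\zeta\prod_{j=1}^k\overline{f_j(m)}\,\tilde f_j\big(m(n_m+h_j)\big).
\]

The differences $m(n_m+h_j)-x$ depend only on $x\bmod L$ and lie in
$[0,H)$, where $H=2A(1+\max h_j)$. Let $V(x)$ be the number of distinct
ones. Each $m(n_m+h_j)$ has a divisor in $(A,2A]$, so the mean of $V$ over
a period is at most $H\delta(A)$. Now restrict $x$ to one class modulo $L$.
The vector $(g_m(x))_{m\in\mathcal S}$ then takes at most $J^{kV}$ values.
For a fixed vector $(g_m)$ with $|g_m|=1$, convexity and (2) give
\begin{align*}
 \E_x\exp\Big(\eps\sum_m\re(g_mF(n_m))\Big)
 &\le\E_x\prod_m\big(\cosh\eps+\re(g_mF(n_m))\sinh\eps\big)\\
 &=(\cosh\eps)^{|\mathcal S|}+o(1).
\end{align*}
Summing over the possible vectors and using Jensen's inequality, we get
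\[
 \eps\,\E_x\sum_m\re\big(g_m(x)F(n_m)\big)
 \le kV\log J+\tfrac12\eps^2|\mathcal S|+o(1).
\]
Average over the classes and divide by $\eps|\mathcal S|$. This bounds
\eqref{lift} by
\[
 \frac{kH\delta(A)\log J}{\eps cA}+O(k\eps)+o(1).
\]
Let $X\to\infty$, then $A\to\infty$, and then $\eps\to0$.
\end{proof}

\subsection{Multipliers}
Bourgain \cite{Bou} proved that for every $\delta>0$ there is $\delta'>0$
such that $\E_{x\in H}e(\xi x/D)\ll_\delta D^{-\delta'}$ for every modulus
$D$, every subgroup $H\le(\Z/D\Z)^*$ with $|H|\ge D^\delta$, and every
$\xi$ coprime to $D$. Take for $H$ the group generated by $q$. Dividing $D$
by a bounded factor changes $\ord_D(q)$ by a bounded factor, so Weyl's
criterion gives the following.

\begin{lemma}\label{digits}
Fix $q\ge2$ and $\delta>0$. If $D$ is large, coprime to $q$, and
$\ord_D(q)\ge D^\delta$, then every digit occurs after the radix point in
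the base $q$ expansion of every reduced fraction with denominator $D$.
\end{lemma}

\begin{lemma}\label{mult}
For all $q\ge2$, $p_*\ge q$ and $\eps>0$ there is a set $\mathcal M$ of
squarefree integers, of positive upper density, such that each
$m\in\mathcal M$ has no prime factor $\le p_*$, satisfies
$\sum_{p\mid m}1/p\le\eps$, and has $\ord_D(q)\ge D^{1/6}$ for all
$D\mid m$.
\end{lemma}
\begin{proof}
Let $\lambda_C(D)$ be the exponent of $(\Z/D\Z)^*$. Let $\mathcal B$
consist of the squares of primes, the primes $p\nmid q$ with
$\ord_p(q)<p^{1/3}$, and the $D$ with $\lambda_C(D)<D^{5/6}$. The primes of
the second kind up to $Y$ divide $\prod_{j<Y^{1/3}}(q^j-1)$, so there are
$O(Y^{2/3})$ of them. By \cite[Theorem~5]{FPS}, for large $Y$ and
$\Delta\ge(\log\log Y)^3$, at most $Y\exp(-0.69(\Delta\log\Delta)^{1/3})$
integers $D\le Y$ have $\lambda_C(D)\le De^{-\Delta}$. Hence
$\sum_{D\in\mathcal B}1/D<\infty$.

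Consider the integers with no prime factor $\le p_*$. Those with a divisor
in $\mathcal B$ have relative upper density at most
$\sum_{D\in\mathcal B,\,D>p_*}1/D$, and the mean of $\sum_{p\mid m}1/p$ is
$\sum_{p>p_*}p^{-2}$. After increasing $p_*$, at least half of them
therefore have no divisor in $\mathcal B$ and satisfy
$\sum_{p\mid m}1/p\le\eps$. If $D$ divides such an $m$, then
\[
 D^{5/6}\le\lambda_C(D)\le\ord_D(q)\prod_{p\mid D}\frac{p-1}{\ord_p(q)}
 \le\ord_D(q)D^{2/3}.\qedhere
\]
\end{proof}

\subsection{Polynomials modulo one}
We use two results on real polynomials of degree at most $d$. In both,
$C_d$ depends only on $d$. The first is the inverse form of Weyl's
inequality, see \cite[Proposition~4.3]{GT} and Proposition~2.2 of its
erratum.

\begin{lemma}\label{weyl}
Let $0<\eta\le1/2$ and $N_1,N_2\ge\eta^{-C_d}$. If
$\phi=\sum\alpha_{ij}x^iy^j$ satisfies
$|\E_{x\le N_1,y\le N_2}e(\phi(x,y))|\ge\eta$, then there is
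$1\le b\le\eta^{-C_d}$ with
$\|b\alpha_{ij}\|\le\eta^{-C_d}N_1^{-i}N_2^{-j}$ for all $(i,j)\ne(0,0)$.
\end{lemma}

\begin{theorem}[{\cite[Theorem~1.1]{May}}]\label{maynard}
If $\phi_1,\dots,\phi_m$ vanish at $0$ and $\rho$ is small in terms of
$d,m$, then there is $1\le v\le\rho^{-C_dm}$ with $\|\phi_j(v)\|\le\rho$
for all $j$.
\end{theorem}

It will be essential that the last exponent is linear in $m$.

The Fej\'er kernel $\Phi_J(\theta)=|\E_{j\le J}e(j\theta)|^2$ has
non-negative coefficients with sum $1$, frequencies less than $J$ in
modulus, and constant term $O(1/J)$. It is $\gg1$ for $\|\theta\|\le1/(4J)$
and $\ll(1+J\|\theta\|)^{-2}$ everywhere. In particular, a real random
variable $\xi$ satisfies
\begin{equation}\label{fejer}
 \PP(\|\xi\|\le\eta)\ll\eta\sum_{|j|\le1/\eta}|\E e(j\xi)|.
\end{equation}
Call a real number $\xi$ \emph{$R$-irrational} if $\|b\xi\|\ge R^{-2}$ for
$1\le b\le R$. By \eqref{fejer},
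\begin{equation}\label{irr}
 \max_{1\le j\le R^3}|\E e(j\xi)|\le R^{-2}
 \ \Longrightarrow\ \PP(\xi\text{ is not $R$-irrational})\ll1/R.
\end{equation}
A quantity is \emph{negligible} if it is $O(X^{-c})$ for some fixed $c>0$.

\begin{lemma}\label{carry}
Fix a non-constant $Q\in\Z[x]$ with $Q(\N)\subset\N_0$, and let
$\eta\asymp X^{-\sigma}$ with fixed $0<\sigma<1$. Uniformly in
$\Delta\in\N$, a negligible proportion of $n\le X$ have
$\{Q(n)/\Delta\}\ge1-\eta$.
\end{lemma}
\begin{proof}
Let $c_Qx^d$ be the leading term. There are no such $n$ unless
$1/\eta\le\Delta\ll X^d$. By \eqref{fejer} with $\eta^{1/2}$ in place of
$\eta$, it suffices to show that
$|\E_{n\le X}e(jQ(n)/\Delta)|<\eta^{1/(8C_d)}$ for
$\eta^{-1/4}\le j\le\eta^{-1/2}$. Otherwise Lemma~\ref{weyl} gives
$b\le\eta^{-1/8}$ with $\|bjc_Q/\Delta\|\ll\eta^{-1/8}/\Delta$. This is
impossible, because $\eta^{-1/4}\le bjc_Q\le\Delta/2$.
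\end{proof}

\subsection{Many differences and few sums}
The next lemma follows from \cite{Ruz}, where one may take $A=B$. With two
sets there is a short proof.

\begin{lemma}\label{ruzsa}
For $s\ge2$ and $\eps>0$ there are $M$ and $A,B\subset\Z/M\Z$ with
$B-A=\Z/M\Z$ and $|B+(s-1)A|\le\eps M$, where $(s-1)A$ is the iterated
sumset.
\end{lemma}
\begin{proof}
Put $b=s+3$ and $M=b^{2bt}$ with $t$ large. The base $b$ digit sum
$\varsigma$ is subadditive on $\Z/M\Z$. Let $\bar\varsigma$ be its mean,
$A=\{\varsigma\le t\}$ and $B_0=\{\varsigma\le\bar\varsigma-st\}$. At least
half of all residues have $\varsigma\le\bar\varsigma+t$ and at least $t$
digits equal to $b-1$. Adding $1$ at $t$ such places causes at least $t$
carries, and leaves a digit sum at most
$\bar\varsigma+2t-(b-1)t=\bar\varsigma-st$. Thus $|B_0-A|\ge M/2$, and
$O(t)$ translates of $B_0-A$, chosen greedily, cover the group. Let $B$ be
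the union of the corresponding translates of $B_0$. Finally,
$B_0+(s-1)A\subset\{\varsigma\le\bar\varsigma-t\}$, whose density is
exponentially small in $t$ by Hoeffding's inequality.
\end{proof}

\begin{lemma}\label{cover}
Fix $q,d,s\ge2$ and $0<\eps<1$. There is $0<\tau\le\eps$ such that for large
$X$ there are a set $\mathcal T\subset[X^\eps]$ of fixed size and a set
$\Theta\subset\R$ with $|\Theta|\le\eps/\tau$, with the following property.
Whenever $1\le q^j\le X^{d+2}$, there is $t\in\mathcal T$ such that for all
$t_2,\dots,t_s\in\mathcal T$ the number $tt_2\cdots t_s/q^j$ is an integer
or equals $b\theta$ with $b\in[X^\tau]$ and $\theta\in\Theta$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{ruzsa} with $\eps/(2d+5)$ and put $\tau=\eps/M$. Let
$T=q^w$ be the largest power of $q$ not exceeding $X^\tau$, and put
\begin{align*}
 \mathcal T&=\{T^\alpha:\ 0\le\alpha<M,\ -\alpha\bmod M\in A\},\\
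 \Theta&=\{T^{-l}:\ 1\le l\le2(d+2)/\tau,\ l\bmod M\in B+(s-1)A\}.
\end{align*}
Given $j$, let $l=\lceil j/w\rceil$ and choose $t=T^\alpha\in\mathcal T$
with $l-\alpha\bmod M\in B$. Then $tt_2\cdots t_s/q^j=q^{wl-j}T^{-l'}$,
where $l'\le l$ and $l'\bmod M\in B+(s-1)A$.
\end{proof}

\section{Proof of the main theorem: equivalent factors}\label{s:eq}
The point of the following proposition is that $p_*$ does not depend on the
number of factors.

\begin{proposition}\label{dilates}
For every finite family $\mathcal F$ of $q$-automatic sequences and every
$\delta>0$ there is $p_*\ge q$ with the following property. Let
$u_0,\dots,u_r\in\N$ have no prime factor $\le p_*$. Suppose that for each
$j\ge1$ the reduced denominator $D_j$ of $u_j/u_0$ satisfies $D_j>1$ and
$\ord_{D_j}(q)\ge D_j^\delta$. If $b_0,\dots,b_r\in\mathcal F$, $b_0$ is
aperiodic and $v_j\in\N_0$, then $\prod_{j=0}^rb_j(u_jn+v_j)$ is aperiodic.
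\end{proposition}

We shall find local changes of the digits of $n$ which average the factor
$j=0$ to zero and leave all other factors unchanged.

\begin{proof}
Take $\mu$ and $\sM$ from Lemma~\ref{semi}. The change of base is harmless
if we halve $\delta$ and take $p_*$ large. Fix a digit $\omega$ with
$\mu(\omega)\in\mathsf I$. Fix $R$ such that all $R$-th powers in $\sM$ are
idempotent and every word of length $R$ has a non-empty factor with
idempotent image. Let $p_*$ exceed $|\sM|$, $q^R$ and the threshold in
Lemma~\ref{digits} for $\delta/2$. It suffices to prove that the product has
mean zero on each class modulo $Nq^c$, where $N$ is coprime to $q$ and
$c\ge0$.

\smallskip\noindent\emph{Step 1: a group of local changes.}
Let $T\ge1$ satisfy $q^T\equiv1\pmod{u_0N}$. A \emph{block} is a word
$(x)_\ell$ with $T\mid\ell$ and $u_j(x+1)\le q^\ell$ for all $j$. Blocks are
closed under concatenation, and
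\[
 \Psi((x)_\ell)=\big(\mu((u_0x)_\ell),\dots,\mu((u_rx)_\ell),\,x\bmod N\big)
\]
is a morphism from the blocks to $\sM^{r+1}\times\Z/N\Z$. Choose $T$ so
that its image $S$ is as small as possible. Each element of $S$ is then the
image of a block whose length is divisible by any prescribed integer.

For each $j$ there is a block for which $(u_jx)_\ell$ ends with $\omega$.
Concatenating these blocks and taking a power, we find an idempotent
$\se=(\se_0,\dots,\se_r,0)\in S$ with all $\se_j\in\mathsf I$. Let
$(x_\se)_{\ell_\se}$ be a block with image $\se$, and put
$E=(u_0x_\se)_{\ell_\se}$. The definition of a block gives:
\begin{itemize}
\item[$(*)$] a word which begins with $E$, has length $\ell$ divisible by
$T$ and has value divisible by $u_0$ equals $(u_0x)_\ell$ for a block
$(x)_\ell$.
\end{itemize}
The set $\Gamma=\se S\se$ is a subsemigroup of the finite group
$\prod_j\se_j\sM\se_j\times\Z/N\Z$, and hence a group. Put
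$G=\se_0\sM\se_0$. Given $g\in G$, take $w$ of length $T$ with $\mu(w)=g$.
Then $(*)$ applies to $(Ew)^{u_0}$, whose image is $g^{u_0}$. Since $u_0$ is
coprime to $|G|$, the group $\Gamma$ projects onto $G$. Therefore
\[
 G_0=\{g\in G:\ (g,\se_1,\dots,\se_r,0)\in\Gamma\}
\]
is normal in $G$. For $0\le n<q^\ell$, let $\gamma_\ell(n)$ be the class of
$\se_0\mu((n)_\ell)\se_0$ in $G/G_0$.

\smallskip\noindent\emph{Step 2: $\gamma_\ell$ has a period independent of
$\ell$.}
Let $q^{\ell_1}>u_0$ and $\ell>\ell_0=\ell_1+2R$. We claim that
\begin{equation}\label{incr}
 \gamma_\ell(n)^{-1}\gamma_\ell(n+u_0)=\gamma_\ell(n')^{-1}\gamma_\ell(n'+u_0)
\end{equation}
whenever $n\equiv n'\pmod{u_0q^{\ell_0}}$ and $n,n'<q^\ell-u_0$. This
implies that $\gamma_\ell$ has period $\Pi=|G|u_0q^{\ell_0}$.

Number the digits from the right and add $u_0$ to $n$. If the carry passes
through all positions in $[\ell_1,\ell_1+R)$, let $v$ be the factor of
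$(n)_\ell$ at these positions. It consists of $R$ digits $q-1$, which turn
into zeros. Otherwise the positions in $[\ell_1+R,\ell_0)$ are unchanged,
and we take there a factor $v$ with idempotent image. In both cases
\[
 (n)_\ell=svt,\qquad(n')_\ell=s'vt,\qquad[s]\equiv[s']\pmod{u_0}.
\]
Replacing $v$ by $v^J$, $J\ge1$, changes neither the images of these two
words nor the images of the words obtained from them by adding $u_0$.

Put $\theta=[v]/(q^{|v|}-1)$. Since $u_0$ is coprime to $q(q^{|v|}-1)$,
there is a word $y$ such that $\kappa=[EyEs]$ satisfies
$(q^{|v|}-1)(\kappa+\theta)\equiv1\pmod{u_0}$. For each $J$ choose a word
$y'$ such that $(*)$ applies to
\[
 EyE\,sv^Jt\,Ey',
\]
and let $u_0x$ be the value of this word. Put $i=|v^JtEy'|$. Replacing $s$
by $s'$ adds to $x$ a multiple $\Delta$ of $q^i$. Adding $u_0$ to the
factor $sv^Jt$ adds $\eta=q^{|Ey'|}$ to $x$. By $(*)$ we obtain four blocks
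of equal length, with values $x$, $x+\eta$, $x+\Delta$, $x+\Delta+\eta$.
Write $\psi=\se\Psi\se$ for their images in $\Gamma$, and consider
\begin{equation}\label{cross}
 \psi(x)^{-1}\,\psi(x+\eta)\,\psi(x+\Delta+\eta)^{-1}\,\psi(x+\Delta).
\end{equation}
Its coordinate in $\Z/N\Z$ is zero.

Let $j\ge1$. As $J\to\infty$, both $u_jx/q^i$ and $u_j(x+\eta)/q^i$ tend to
$(\kappa+\theta)u_j/u_0$. The reduced denominator of this number is $D_j$
times a divisor of $q^{|v|}-1$. It is thus coprime to $q$ and at most
$D_j^2$. By Lemma~\ref{digits} the expansion of the limit, which does not
terminate, contains $\omega$ after the radix point. For large $J$ the
expansions of $u_jx$ and $u_j(x+\eta)$ therefore agree from the top down to
an occurrence of $\omega$ below position $i$. Since $q^i\mid\Delta$, the
four words in coordinate $j$ have the form
\[
 \sigma\omega\tau,\qquad\sigma\omega\tau',\qquad
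 \sigma'\omega\tau,\qquad\sigma'\omega\tau'.
\]
As $\mu(\omega)\in\sM\se_j\sM$, the corresponding elements of
$\se_j\sM\se_j$ have the form $gh$, $gh'$, $g'h$, $g'h'$. So the $j$-th
coordinate of \eqref{cross} is trivial.

For large $J$ this holds for all $j\ge1$, and then the zeroth coordinate of
\eqref{cross} lies in $G_0$. Modulo $G_0$ it is conjugate to
$\gamma_\ell(n)^{-1}\gamma_\ell(n+u_0)\gamma_\ell(n'+u_0)^{-1}\gamma_\ell(n')$.
This proves \eqref{incr}.

\smallskip\noindent\emph{Step 3: cancellation over $G_0$.}
We show that
\begin{equation}\label{zero}
 \sum_{g\in G_0}b_0(\mathsf sg\mathsf t)=0
 \qquad\text{for all }\mathsf s,\mathsf t\in\sM.
\end{equation}
The sum
$\beta_\ell(n)=\sum_{g\in G_0}b_0(\mathsf s\se_0\mu((n)_\ell)\se_0g\mathsf t)$
depends only on $\gamma_\ell(n)$. It is thus constant on each class modulo
$\Pi$ in $[0,q^\ell)$. Every element of $\sM$ is the image of a digit, so
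also $\beta_\ell(n)=\sum_gb_0(c_0q^{\ell+1}+qn+c_g)$ with fixed digits
$c_0,c_g$. Since $b_0$ is aperiodic, the averages of $\beta_\ell$ over these
classes tend to $0$, and hence $\max|\beta_\ell|\to0$. For every $\ell$
there is $n$ with $\mu((n)_\ell)=\se_0$, and \eqref{zero} follows.

\smallskip\noindent\emph{Step 4: conclusion.}
For $g\in G_0$ choose a block with image $(g,\se_1,\dots,\se_r,0)$ and
length divisible by $\ell_\se$. After appending copies of
$(x_\se)_{\ell_\se}$, these blocks $(x_g)_\ell$ have a common length. Take
$\ell'\ge c$ with $q^{\ell'}>u_j+v_j$ for all $j$. Cut the expansion of $n$,
from the right, into segments of length $\ell+\ell'$. Call a segment marked
if it equals some $(x_g)_\ell0^{\ell'}$.

Partition the integers having a marked segment among the lowest $K$ into
sets of size $|G_0|$, by varying $g$ in the lowest marked segment. On such
a set $n\bmod Nq^c$ is constant. The expansion of $u_jn+v_j$ is
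$(u_jx_g)_\ell$ between two words which do not depend on $g$. So the factors
with $j\ge1$ are constant, and the factor with $j=0$ sums to zero by
\eqref{zero}. The sets have diameter bounded in terms of $K$, and the
density of the remaining integers tends to $0$ as $K\to\infty$.
\end{proof}

\section{Proof of the main theorem: inequivalent factors}\label{s:ineq}

\begin{proposition}\label{poly}
If $F(n)=\prod_{i=0}^ra_i(Q_i(n))$ is a uniform product, then
$\E_{n\le X}F(n)$ is negligible.
\end{proposition}

Let $d\ge2$ bound the degrees of the $Q_i$. We may assume that
Lemma~\ref{semi} holds for $a_i$ in the base $q_i$ itself. We shall read
$Q_i(n)$ in base $K_i=q_i^\ell$, where $\ell=\lfloor\kappa\log X\rfloor$ and
$\kappa>0$ is small. Put $K=K_0$, choose
$\Delta=K^{l_0}\in[X^{1/11},X^{1/10}]$, and put $\psi=Q_0/\Delta$. The
constant $\kappa$ is chosen only in Section~\ref{ss:elim}. \emph{All
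constants before that point are independent of it.}

\subsection{Separating one digit from the others}
A \emph{test polynomial} is a polynomial
\[
 \gamma=\xi\,Q_0'/\Delta+\xi'\,Q_i'/K_i^{\,l},
\]
where $l\ge1$, $(i,l)\ne(0,l_0)$, and $\xi,\xi'$ are integers with
$0<|\xi|\le K/4$ and $|\xi'|\le K_i/4$.

\begin{lemma}\label{dioph}
Let $\sigma>0$ be small and fixed, and suppose that all $K_i\le X^\sigma$.
If $\gamma$ is a test polynomial and $(x,h)$ is uniform in
$[X]\times[X^{1/2}]$, then $h\gamma(x)$ is $X^\sigma$-irrational with
probability $1-O(X^{-\sigma})$.
\end{lemma}
\begin{proof}
By \eqref{irr} and Lemma~\ref{weyl}, it suffices to rule out an integer
$1\le b\le X^{O(\sigma)}$ for which all coefficients of $b\gamma$ lie within
$X^{-2/5}$ of integers. Below, $B\ne0$ and $B'$ are integers of size
$X^{O(\sigma)}$, so that $1/\Delta\le|B|/\Delta\le1/4$.

If $Q_0',Q_i'$ are linearly independent, we eliminate $\xi'/K_i^l$ between
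two coefficients and get $\|B/\Delta\|\ll X^{-2/5}$, which is false.
Otherwise $i=0$ or $q_0,q_i$ are multiplicatively independent. Let $c_i$ be
the leading coefficient of $Q_i'$. One coefficient of $b\gamma$ is
\[
 \vartheta=B/\Delta+B'/\Delta',\qquad
 B=b\xi c_0,\quad B'=b\xi'c_i,\quad\Delta'=K_i^l.
\]
We show that either $|B'/\Delta'|\le|B|/(4\Delta)$, or $\vartheta\notin\Z$
and $\Delta'\le\Delta^2$. In both cases
$\|\vartheta\|\ge\Delta^{-3}>X^{-2/5}$, as required.

If $i=0$ and $l>l_0$, the first alternative holds. If $i=0$ and $l<l_0$,
take $p$ with $\nu_p(\xi)<\nu_p(K)$. Then
$\nu_p(\vartheta)=\nu_p(B/\Delta)<0$.

Suppose that the bases are independent. The vectors
$(\nu_p(q_0)\log p/\log q_0)_p$ and $(\nu_p(q_i)\log p/\log q_i)_p$ are
distinct and both have sum $1$. So there are $p$ and $0<\rho\le1$ with
$\nu_p(q_0)/\log q_0>(1+\rho)\nu_p(q_i)/\log q_i$. If
$\Delta'\ge\Delta^{1+\rho}$, the first alternative holds for small
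$\sigma$. If not, then $\nu_p(\Delta)-\nu_p(\Delta')\gg\log X$. For small
$\sigma$ this gives $\nu_p(B/\Delta)<-\nu_p(\Delta')$, so
$\vartheta\notin\Z$.
\end{proof}

\subsection{Linearisation}
A \emph{box} of dimension $k$ and size $Y=X^\upsilon$, with $k$ and
$\upsilon>0$ fixed, is a random point $(x_0,h_1,\dots,h_k)\in\N^{k+1}$. We
call $x_0$ its base point and the $h_\alpha$ its directions. With
$\mathbf y$ uniform in $[Y]^k$ and independent of the box, put
$x=x_0+\mathbf y\cdot\mathbf h$ and $R=Y^{1/20}$. The box is \emph{good} if
\begin{itemize}
\item[(B1)] the law of $x$ is at negligible total variation distance from
the uniform law on $[X]$;
\item[(B2)] for each test polynomial $\gamma$, all $h_\alpha\gamma(x)$ are
$R$-irrational except with a probability which is negligible, uniformly in
$\gamma$.
\end{itemize}
By Lemma~\ref{dioph}, a uniform point of $[X]\times[X^{1/2}]$ is a good box
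of dimension $1$ and size $X^{20\sigma}$.

A \emph{phase} is a polynomial $\phi=Q_i/q_i^j$ with
$1\le q_i^j\le X^{d+2}$. Write $\phi_{[f]}=\phi^{(f)}/f!$. A direction
$h_\alpha$ is \emph{$s$-flat} for $\phi$ if, with probability one,
\begin{equation}\label{flat}
 \|\phi_{[f]}(x_0)h_\alpha h_{\alpha_2}\cdots h_{\alpha_f}\|\le Y^{-3d}
 \qquad\text{for all }f>s\text{ and all }\alpha_2,\dots,\alpha_f.
\end{equation}
Every direction is $d$-flat for every phase.

\begin{lemma}\label{step}
Take a good box and $2\le s\le d$. Let $\mathcal P$ be either $\{\psi\}$ or
the set of all phases with a given index $i$. There is a good box with base
point $x$ and directions $h_\alpha vt$ $(\alpha\le k,\ t\in\mathcal T)$,
where $v$ is random, such that for every phase $\phi$:
\begin{enumerate}
\item if $h_\alpha$ is $s'$-flat for $\phi$, for some $s'\ge1$, then so are
all the $h_\alpha vt$;
\item if $\phi\in\mathcal P$ and $h_\alpha$ is $s$-flat for $\phi$, then one
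of the $h_\alpha vt$ is $(s-1)$-flat for $\phi$.
\end{enumerate}
If $\mathcal P=\{\psi\}$, then $\mathcal T=\{1\}$.
\end{lemma}
\begin{proof}
Let $Q$ be the numerator of the phases in $\mathcal P$, and let $\eps$ be
small in terms of $d,k,\upsilon$. If $\mathcal P=\{\psi\}$, put
$\tau=\eps$, $\mathcal T=\{1\}$ and $\Theta=\{1/\Delta\}$. Otherwise take
$\tau,\mathcal T,\Theta$ from Lemma~\ref{cover}. List the numbers
$\theta\,Q_{[s]}(x_0)h_{\alpha_1}\cdots h_{\alpha_s}$, $\theta\in\Theta$, as
$\zeta_1,\dots,\zeta_m$. Then $m\le k^d\eps/\tau$. Put $\rho=X^{-2\tau}$,
$V=Y^{1/4}$ and
\[
 W(v)=\prod_{j=1}^m\max\big(0,\,1-\|\zeta_jv^s\|/\rho\big).
\]
Given the box, choose $v\in[V]$ with probability proportional to $W(v)$,
independently of $\mathbf y$.

Let $V_0=(2/\rho)^{C_dm}\ll X^{2C_dk^d\eps}$. By Theorem~\ref{maynard}, each
$u\le V/V_0$ has a multiple $uu'$ with $u'\le V_0$ and $W(uu')\ge2^{-m}$. An
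integer arises in this way from at most $V_0$ values of $u$. So the mean of
$W$ on $[V]$ is $\gg V_0^{-2}$. Also, the Fourier expansion of the factors
writes $W$ as a convex combination of functions $e(\zeta v^s)$.

Let $\beta$ be $R$-irrational and $1\le j\le R^{1/2}$. Since $s\ge2$ and
$V=R^5$, Lemma~\ref{weyl} applied to the linear coefficient shows that the
mean of $e(\zeta v^s+j\beta v)$ on $[V]$ has modulus at most
$R^{-1/(2C_d)}$, for every $\zeta$. For small $\eps$ our random $v$
therefore satisfies
\begin{equation}\label{vequi}
 |\E\,e(j\beta v)|\le R^{-1/(4C_d)}\qquad(1\le j\le R^{1/2}).
\end{equation}

Give the new box size $Y'=X^{\upsilon'}$, with $\upsilon'$ small in terms of
$d,\upsilon,\tau$. Condition on the old box and on $\mathbf y$, and apply
\eqref{vequi} with $\beta=h_\alpha\gamma(x)$. By \eqref{irr} and (B2), all
$h_\alpha vt\gamma(x)$ are $Y'^{1/20}$-irrational except with negligible
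probability. The random point of the new box is
$x'=x_0+(\mathbf y+\mathbf z)\cdot\mathbf h$, where
$z_\alpha=v\sum_tty'_{\alpha,t}\le Y^{1/2}$. Since $\mathbf y$ is
independent of $(x_0,\mathbf h,v,\mathbf z)$, the laws of
$(x',\mathbf h,v)$ and $(x,\mathbf h,v)$ differ by $O(Y^{-1/2})$. Hence the
new box is good.

For flatness in the new box we must consider
\[
 \sum_{g\ge f}\binom gf\phi_{[g]}(x_0)(\mathbf y\cdot\mathbf h)^{g-f}\,
 h_\alpha h_{\alpha_2}\cdots h_{\alpha_f}\,v^f\,tt_2\cdots t_f.
\]
If $h_\alpha$ is $s'$-flat, each term with $g>s'$ is $O(Y^{-2d})$ modulo
$1$, by \eqref{flat}. This gives (1). For (2) only the term $f=g=s$ remains.
Take for $t$ the element of $\mathcal T$ attached to the denominator of
$\phi$. This term is then an integer or equals $b\zeta_jv^s$ with
$b\le X^\tau$, so it is within $X^{-\tau}$ of an integer.
\end{proof}

Apply Lemma~\ref{step} with $s=d,d-1,\dots,2$, first to $\{\psi\}$ and then
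to each index $i$. We obtain a good box in which \emph{every direction is
$1$-flat for $\psi$, and every phase has a $1$-flat direction.} Its
dimension, its size and the exponents in (B1) and (B2) do not depend on
$\kappa$.

\subsection{Removing digits}\label{ss:elim}
\begin{proof}[Proof of Proposition~\ref{poly}]
We use the box just constructed. Choose $\kappa$ small in terms of all
previous constants, and let $\eta=X^{-\kappa'}$ with $\kappa'>0$ chosen
last. For $w=(i,l)$ with $l\ge1$ and $K_i^l\le X^{d+2}$, put
\[
 \phi_w=Q_i/K_i^l,\qquad Z_w(n)=\lfloor K_i\{\phi_w(n)\}\rfloor.
\]
For $n\le X$ these are the digits of $Q_i(n)$ in base $K_i$. Let
$w_0=(0,l_0)$, and let $\Omega$ be the set of the other $w$. Then
$2\le|\Omega|\ll1$. Split according to the images $\mu((Z_w(n))_\ell)$,
$w\in\Omega$. This writes $F$ on $[X]$ as a linear combination, with
bounded coefficients, of $O(1)$ terms
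\begin{equation}\label{term}
 g(Z_{w_0}(n))\prod_{w\in\Omega}g_w(Z_w(n)),
\end{equation}
where $|g_w|\le1$ and $g$ is as in Lemma~\ref{box} with $a=a_0$. We estimate
the mean of one term.

For $w=(i,l)\in\Omega$, let $h_w$ be a $1$-flat direction for $\phi_w$.
Put $U=\lfloor Y^{1/2}\rfloor$ and
\begin{gather*}
 \beta_w=\phi_w'(x_0)h_w,\qquad\gamma_w=\psi'(x_0)h_w,\\
 B_w=\{0\le u<U:\ \|\beta_wu\|\le\eta/K_i\}.
\end{gather*}
Given the box, choose $u_w\in B_w$ uniformly, independently of one another
and of $\mathbf y$. Let $n=x+\sum_wu_wh_w$. Shifting $\mathbf y$ shows that
$n$ and each $n-u_wh_w$ satisfy (B1). By flatness we have, modulo $1$,
\begin{align}
 \phi_w(n)&\equiv\phi_w(n-u_wh_w)+\beta_wu_w+O(Y^{-2d}),\label{lin1}\\
 \psi(n)&\equiv\psi(x)+\sum_w\gamma_wu_w+O(Y^{-2d}).\label{lin2}
\end{align}
By \eqref{lin1}, $Z_w(n)=Z_w(n-u_wh_w)$ unless $\{K_i\phi_w\}\ge1-2\eta$ at
one of the two points. This has negligible probability by
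Lemma~\ref{carry}. So the factor $g_w$ in \eqref{term} may be replaced by
one which does not depend on $u_w$.

Write $K\{\gamma_wu_w\}=z_w+\tau_w$ with $z_w\in\Z$ and $0\le\tau_w<1$, and
round $\tau_w$ up to a multiple $\tilde\tau_w$ of $\eta$. By \eqref{lin2},
\[
 Z_{w_0}(n)\equiv\Big\lfloor K\psi(x)+\eta+\sum_w\tilde\tau_w\Big\rfloor
 +\sum_wz_w\pmod K
\]
unless $\{K\psi(n)\}\ge1-(|\Omega|+2)\eta$. This too has negligible
probability.

We claim that, outside a set of boxes of negligible probability, the
conditional law of $z_w$ satisfies
\begin{equation}\label{dens}
 \PP(z_w=z)\ll1/(\eta K)\qquad\text{for all }w\in\Omega,\ 0\le z<K.
\end{equation}
There are $X^{O(\kappa)}$ test polynomials $\xi\psi'+\xi'\phi_w'$ with
$w\in\Omega$, so (B2) applies to all of them at once. By flatness,
$\psi'(x)h_w$ and $\phi'_w(x)h_w$ agree modulo $1$ with $\gamma_w$ and
$\beta_w$ up to $O(Y^{-2d})$. Outside a negligible set we thus have
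$\|\xi\gamma_w+\xi'\beta_w\|\ge R^{-2}/2$ for $0<|\xi|\le K/4$ and
$|\xi'|\le K_i/4$. Summing geometric series, we see that the number of
$u\in B_w$ giving $z_w=z$ is
\[
 \ll\sum_{0\le u<U}\Phi_{K/4}(\gamma_wu-z/K)\,\Phi_{K_i/4}(\beta_wu)
 \ll\frac1K\sum_{0\le u<U}\Phi_{K_i/4}(\beta_wu)+R^2.
\]
An arc of length $\eta/K_i$ contains $\beta_wu$ for at most $|B_w|$ values
$0\le u<U$, as one sees by subtracting the least of them. So the last sum is
$O(|B_w|/\eta)$, and $|B_w|/(\eta K)\gg U/(KK_i)\ge R^2$. This proves
\eqref{dens}.

Now fix a box satisfying \eqref{dens}, and fix $\mathbf y$. Split according
to the $O(\eta^{-|\Omega|})$ values of $(\tilde\tau_w)$. The condition on
$\tilde\tau_w$ involves $u_w$ alone. Each part therefore has the form
$\E\,g(z_0+\sum z_w)\prod_wF_w$, where $|F_w|\le1$ and $F_w$ does not depend
on $u_w$. For each $w$ and each possible $z$, sample in advance a value of
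$u_w$ conditioned on $z_w=z$. This turns each $u_w$ into a function of
$z_w$. The density of $z_w$ with respect to the uniform law is a function of
one variable, bounded by $O(1/\eta)$. Lemma~\ref{box} now bounds the total
by $O(\eta^{-2|\Omega|}K^{-c})$, which is negligible for small $\kappa'$.
\end{proof}

\subsection{End of the proof}
\begin{proof}[Proof of Proposition~\ref{unif}]
Let $F=\prod_ia_i(P_i(n))$ be a uniform product. Its restriction to a
progression is again one, so $F$ is aperiodic by Proposition~\ref{poly}. We
verify the hypothesis of Theorem~\ref{crit}.

Passing to powers, assume that each $q_i$ either equals $q=q_0$ or is
independent of it. Let $d=\deg P_0$ and let $c_i$ be the leading coefficient
of $P_i$. Let $\mathcal F$ consist of the sequences $a_i(u'n+v')$ with
$q_i=q$, $u'\mid c_i$ and $0\le v'<u'$, and of their conjugates. Take
$p_*\ge\max c_i$ as in Proposition~\ref{dilates} with $\delta=1/(6d)$, and
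take $\mathcal M$ from Lemma~\ref{mult}.

Let $m_1<\dots<m_s$ belong to $\mathcal M$. It suffices to show that
$\prod_jF_j(\lceil x/m_j\rceil)$ has mean zero along $x=Ly+x_0$, $y\in\N$,
whenever $x_0\ge0$ and all $m_j$ divide $L$. Then
$Q_{ij}(y)=P_i(\lceil x/m_j\rceil)$ is a polynomial in $y$. Let $I$ be the
set of $(i,j)$ for which $(q_i,Q_{ij})$ is equivalent to $(q,Q_{01})$. Since
$F$ is a uniform product, the only element of $I$ with $j=1$ is $(0,1)$.

By Lemma~\ref{merge}, $Q_{ij}=u_{ij}Q+v_{ij}$ for $(i,j)\in I$. The $u_{ij}$
are proportional to $c_im_j^{-d}$ and have no common factor. Hence $u_{ij}$
divides $c_i(m_1\cdots m_s/m_j)^d$. So $u_{ij}=u'_{ij}u''_{ij}$, where
$u'_{ij}\mid c_i$, the integer $u''_{ij}$ has no prime factor $\le p_*$, and
\[
 u''_{ij}/u''_{01}=(m_1/m_j)^d.
\]
For $j>1$ this fraction has reduced denominator $D^d$ with $1<D\mid m_j$,
and $\ord_{D^d}(q)\ge D^{1/6}$.

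The factors indexed by $I$ thus multiply to $b(Q(y))$, where
$b(n)=\prod_Ib_{ij}(u''_{ij}n+v''_{ij})$ with $b_{ij}\in\mathcal F$,
$v''_{ij}\ge0$ and $b_{01}$ aperiodic. By Proposition~\ref{dilates}, the
$q$-automatic sequence $b$ is aperiodic. The whole expression is therefore
a uniform product in $y$, and it has mean zero by Proposition~\ref{poly}.
\end{proof}

This completes the proof of Theorem~\ref{main}.

\section{Remarks}\label{s:rem}
\subsection{Sign patterns}
The sequence $\mathbf t$ is aperiodic \cite{Gel}. If $\deg P\ge2$, no two of
the polynomials $P'(x+j)$ are proportional. Every non-empty product of
distinct sequences $\mathbf t(P(n+j))$ is therefore a uniform product.
Corollary~\ref{signs} follows by expanding
$\prod_j(1+\sigma_j\boldsymbol\lambda(n+j))(1+\sigma_j'\mathbf t(P(n+j)))$
and applying \eqref{orth}.

\subsection{Multiplicative polynomially automatic sequences}
The dense case of the classification in \cite{KLM} starts from the fact
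that the sequence agrees with a Dirichlet character away from finitely many
primes. This remains true in the larger class.

\begin{proposition}
Let $f$ be multiplicative and polynomially automatic. Either $f$ vanishes
on a set of density one, or there is a Dirichlet character $\chi$ such that
$f(n)=\chi(n)$ for all $n$ coprime to its modulus.
\end{proposition}
\begin{proof}
As $f$ takes finitely many values, $|f(p^j)|>1$ occurs for only finitely
many $p$. So $f$ is a linear combination of multiplicative functions bounded
by $1$. Write $f=F_\str+F_\uni$. Then $F_\uni$ is orthogonal to $f$ and to
$F_\str$, hence to itself. Thus $f$ is $N$-structured.

Let $\mathbb L$ denote the logarithmic mean, which exists for structured
sequences. The support of $f$ has a density, because its indicator is
multiplicative. Suppose that this density is positive. Then
$\mathbb L(|f|^2)>0$, so $\mathbb L(H)\ne0$ for some
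$H(n)=f(n)n^{-it}1_{n\equiv b\bmod M}$, where $M$ is a power of $N$. For
$u$ coprime to $N$,
\[
 \mathbb L\big(H(un)1_{(n,u)=1}\big)=\mathbb L\big(H(n)1_{(n,u)=1}\big)
 =\frac{\varphi(u)}u\,\mathbb L(H).
\]
Indeed, this holds for each $e(b'n/N^\ell)n^{it'}$ in place of $H$, and it
passes to limits in $\|\cdot\|_B$. If $u\equiv1\pmod M$ and $(n,u)=1$, then
$H(un)=f(u)u^{-it}H(n)$. Hence $f(u)=u^{it}$ for these $u$, and $t=0$
because $f$ takes finitely many values.

Let $n\equiv n'\pmod M$ be coprime to $M$. Choose $w$ coprime to $nn'$ with
$nw\equiv1\pmod M$. Then $f(n)f(w)=1=f(n')f(w)$. So $f$ induces a character
of $(\Z/M\Z)^*$.
\end{proof}

Our method says nothing about the case of density zero, which \cite{KLM}
also settles for automatic sequences.

\subsection{Other weights}
Theorem~\ref{crit} is not tied to automata. Let $c>0$ be rational and not
an integer, and let $F(n)=e(n^c)$. For distinct squarefree $m_j$, the
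numbers $m_j^{-c}$ are linearly independent over $\mathbb Q$, by
Besicovitch's theorem on radicals. Along $x=Ly+x_0$ as above, the phase
$\sum_j\pm\lceil x/m_j\rceil^c$ is thus a series in the powers
$y^c,y^{c-1},\dots$ with non-zero leading coefficient. It is
equidistributed modulo $1$ by the theorems of Fej\'er and van der Corput.
Hence $e(n^c)$ also satisfies \eqref{orth}.

\begin{thebibliography}{99}
\bibitem{AS} J.-P. Allouche and J. Shallit, \emph{Automatic sequences},
Cambridge University Press, 2003.
\bibitem{Bou} J. Bourgain, Exponential sum estimates over subgroups of
$\Z_q^*$, $q$ arbitrary, \emph{J. Anal. Math.} 97 (2005), 317--355.
\bibitem{BSZ} J. Bourgain, P. Sarnak and T. Ziegler, Disjointness of
Moebius from horocycle flows, in \emph{Dev. Math.} 28, Springer, 2013,
67--83.
\bibitem{BKM} J. Byszewski, J. Konieczny and C. M\"ullner, Gowers norms for
automatic sequences, \emph{Discrete Anal.} 2023:4.
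\bibitem{DMR} M. Drmota, C. Mauduit and J. Rivat, Normality along squares,
\emph{J. Eur. Math. Soc.} 21 (2019), 507--548.
\bibitem{Erd} P. Erd\H os, Note on sequences of integers no one of which is
divisible by any other, \emph{J. London Math. Soc.} 10 (1935), 126--128.
\bibitem{FH} N. Frantzikinakis and B. Host, Furstenberg systems of bounded
multiplicative functions and applications, \emph{Int. Math. Res. Not.}
(2021), arXiv:1804.08556.
\bibitem{FPS} J. B. Friedlander, C. Pomerance and I. E. Shparlinski, Period
of the power generator and small values of Carmichael's function,
\emph{Math. Comp.} 70 (2001), 1591--1605; corrigendum, 71 (2002).
\bibitem{Gel} A. O. Gelfond, Sur les nombres qui ont des propri\'et\'es
additives et multiplicatives donn\'ees, \emph{Acta Arith.} 13 (1967/68),
259--265.
\bibitem{GT} B. Green and T. Tao, The quantitative behaviour of polynomial
orbits on nilmanifolds, \emph{Ann. of Math.} 175 (2012), 465--540; erratum,
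arXiv:1311.6170.
\bibitem{Hai} J. A. Haight, Difference covers which have small $k$-sums for
any $k$, \emph{Mathematika} 20 (1973), 109--118.
\bibitem{Kat} I. K\'atai, A remark on a theorem of H. Daboussi, \emph{Acta
Math. Hungar.} 47 (1986), 223--225.
\bibitem{KLM} J. Konieczny, M. Lema\'nczyk and C. M\"ullner, Multiplicative
automatic sequences, \emph{Math. Z.} 300 (2022), 1297--1318.
\bibitem{LM} M. Lema\'nczyk and C. M\"ullner, Automatic sequences are
orthogonal to aperiodic multiplicative functions, \emph{Discrete Contin.
Dyn. Syst.} 40 (2020), 6877--6918.
\bibitem{MR} C. Mauduit and J. Rivat, La somme des chiffres des carr\'es,
\emph{Acta Math.} 203 (2009), 107--148.
\bibitem{May} J. Maynard, Simultaneous small fractional parts of
polynomials, \emph{Geom. Funct. Anal.} 31 (2021), 150--179.
\bibitem{Mul} C. M\"ullner, Automatic sequences fulfill the Sarnak
conjecture, \emph{Duke Math. J.} 166 (2017), 3219--3290.
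\bibitem{MS} C. M\"ullner and A. Shubin, Prime numbers in several bases,
arXiv:2612.37592.
\bibitem{OAI} OpenAI, Ordinary two-point correlations of multiplicative
functions, preprint, 2026, \texttt{github.com/openai/math}.
\bibitem{Pil} C. Pilatte, Improved bounds for the two-point logarithmic
Chowla conjecture, arXiv:2310.19357.
\bibitem{Ruz} I. Z. Ruzsa, More differences than multiple sums,
arXiv:1601.04146.
\bibitem{Sp1} L. Spiegelhofer, The level of distribution of the Thue--Morse
sequence, \emph{Compos. Math.} 156 (2020), 2560--2587.
\bibitem{Sp2} L. Spiegelhofer, Thue--Morse along the sequence of cubes,
arXiv:2308.09498.
\bibitem{Tao} T. Tao, The logarithmically averaged Chowla and Elliott
conjectures for two-point correlations, \emph{Forum Math. Pi} 4 (2016), e8.
\bibitem{TT} T. Tao and J. Ter\"av\"ainen, The structure of correlations of
multiplicative functions at almost all scales, with applications to the
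Chowla and Elliott conjectures, \emph{Algebra Number Theory} 13 (2019),
2103--2150.
\end{thebibliography}
\end{document}
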